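\documentclass[12pt]{amsproc}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{geometry}
\theoremstyle{plain}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Controllability of viscous Hamilton--Jacobi equations]
{Controllability of viscous Hamilton--Jacobi equations up to the critical logarithmic exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the heat equation with the gradient term
$\pm|\nabla y|\log^q(1+|\nabla y|)$ in a smooth bounded domain of
$\R^n$, $n\geq2$, controlled from an arbitrary open subset. Global
controllability in any time was proved for $q<1/2$ by Doubova,
Fern\'andez-Cara, Gonz\'alez-Burgos and Zuazua \cite{DFGZ}. It fails
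for $q>1$, because of the waiting time found by Porretta and Zuazua
\cite{PZ}. We close this gap. For every $q\leq1$, the equation is
approximately controllable and exactly controllable to trajectories,
in any time and from data of any size.
\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the global controllability of viscous
Hamilton--Jacobi equations. The control system is
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
y_t-\Delta y+H(\nabla y)=v\,\mathbf 1_\omega &\quad\mbox{in } Q=(0,T)\times\Omega,\medskip\\
y=0 &\quad\mbox{on } (0,T)\times\partial\Omega,\medskip\\
y(0)=y_0 &\quad\mbox{in } \Omega.
\end{array}\right.
\end{equation}
Here $\Omega\subset\R^n$ is bounded, connected and smooth,
$\omega\subset\Omega$ is open and nonempty, and the control $v$ is
bounded. The initial state lies in $C_0(\Omega)$, the space of
continuous functions on $\overline\Omega$ that vanish on
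$\partial\Omega$. Such equations describe value functions in stochastic
control \cite{LL} and growing interfaces \cite{KPZ}. The system is
\emph{null controllable} in time $T$ if every $y_0$ can be steered to
$y(T)=0$. It is \emph{approximately controllable} in time $T$ if, for
every $y_0$, the reachable states $y(T)$ are dense in $C_0(\Omega)$.

Both properties hold for the heat equation in any time, by the work of
Lebeau and Robbiano \cite{LR} and of Fursikov and Imanuvilov \cite{FI}.
Controllability persists under globally Lipschitz perturbations
\cite{FeZ}, \cite{IY}. A basic question is how much superlinear growth
is allowed. For terms depending on $y$ alone, it was studied by
Fern\'andez-Cara and Zuazua \cite{FZ}, Barbu \cite{B} and Le Balc'h
\cite{LB}. For gradient terms, the model case is
\begin{equation}\label{model}
H(p)=\lambda|p|\log^q(1+|p|),\qquad \lambda\in\R\setminus\{0\},\quad q>0.
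\end{equation}
Doubova, Fern\'andez-Cara, Gonz\'alez-Burgos and Zuazua \cite{DFGZ}
obtained null and approximate controllability in any time for a class
of nonlinearities which contains \eqref{model} when
$$q<\tfrac12 .$$
They regard $H(\nabla y)$ as a drift term $B\cdot\nabla y$. For a
bounded drift, Carleman estimates provide a null control with
\begin{equation}\label{cost}
\|v\|_{L^\infty}\leq e^{C(1+\|B\|_{L^\infty}^2)}\|y_0\|_{L^2}.
\end{equation}
A state of size $e^K$ produces a drift of size $K^q$, so the square in
\eqref{cost} accounts for the exponent $1/2$.

Porretta and Zuazua \cite{PZ} showed that viscous Hamilton--Jacobi
equations can be steered to zero after a waiting time depending on the
data. They also showed that this waiting time is unavoidable when $H$
grows too fast. For \eqref{model} the obstruction appears as soon as
$$q>1 .$$
To our knowledge, the range $1/2\leq q\leq1$ has remained open. We
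settle it in every dimension $n\geq2$, including the endpoint $q=1$ with
no restriction on $\lambda$.

We work with Hamiltonians satisfying two conditions, for some $C_H>0$
and $0<r_0<1$.
\begin{itemize}
\item[(H1)] $H\in C^1(\R^n;\R)$ and $|\nabla H(p)|\leq C_H\log(2+|p|)$.
\item[(H2)] The function $L(w,\xi)=e^{-w}H(e^w\xi)$ extends
holomorphically from the real points to the whole of
$$\big\{(w,\xi)\in\mathbb C\times\mathbb C^n:\ \operatorname{Re}w>1/r_0,\
|\operatorname{Im}w|<r_0\operatorname{Re}w,\
\operatorname{dist}(\xi,S^{n-1})<r_0\big\},$$
and $|L(w,\xi)|\leq C_H|w|$ there.
\end{itemize}
Condition (H2) concerns large $|p|$ only. For \eqref{model} we have
$$L(w,\xi)=\lambda\sqrt{\xi\cdot\xi}\,
\big(w+\log(\sqrt{\xi\cdot\xi}+e^{-w})\big)^q,$$
so both conditions hold if $0<q\leq1$. They also hold for
$(a\cdot p)\log^q(1+|p|)$ with $a\in\R^n$ and $0<q\leq 1$, and they are
preserved by sums and by rotations. No sign or convexity is assumed.

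\begin{theorem}\label{th1}
Let $n\geq2$ and assume {\rm(H1)} and {\rm(H2)}. For all $T>0$,
$y_0,y_1\in C_0(\Omega)$ and $\epsilon>0$, there is a control
$v\in C_c((0,T)\times\omega)$ such that the solution of \eqref{sys}
satisfies
$$\|y(T)-y_1\|_{L^\infty(\Omega)}\leq\epsilon .$$
\end{theorem}

A local argument then gives exact controllability to trajectories.

\begin{corollary}\label{cor1}
Under the same assumptions, let $\hat y$ be any solution of \eqref{sys}
with initial state in $C_0(\Omega)$ and bounded control. For every
$y_0\in C_0(\Omega)$ there is a bounded control such that
$y(T)=\hat y(T)$. In particular, if $H(0)=0$, then \eqref{sys} is null
controllable in every time $T>0$.
\end{corollary}

For the model equation this determines the threshold.

\begin{theorem}\label{th2}
Let $n\geq2$, $T>0$ and $\Omega\setminus\overline\omega\neq\emptyset$,
and let $H$ be given by \eqref{model}. Then \eqref{sys} is null
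controllable in time $T$ if and only if $q\leq1$. The same holds for
approximate controllability.
\end{theorem}

The proof of Theorem \ref{th1} does not use \eqref{cost}. We fill a
thin lens next to the control region with a wave resembling
$K^{-1}e^{Kx_1}\cos Kx_2$. Its gradient never vanishes, so the drift it
creates is a regular function of the phase. Across such a drift, a
smooth signal can be transmitted with an amplitude much smaller than
that of the wave. The lens thus acts as an additional control region,
and the step can be repeated.

Several ingredients are classical. Linearizing about a large auxiliary
trajectory is the principle of Coron's return method \cite{C}. Wolff
\cite{Wo} used exponential waves with nonvanishing gradient for the
$p$-Laplacian. The ansatz with unknown phases comes from nonlinear
geometric optics \cite{Wh}. Our norms are of the type used by Duchon and
Robert \cite{DR}, and truncating frequencies to obtain exponentially
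small errors is familiar from averaging theory \cite{M}.

The wave is constructed in Section 2. In Section 3 it is used to enlarge
the control region, and Section 4 contains the proofs of the main
results. The values of the constants $C$ and $C'$ may change between
formulas, and their dependence is specified where they occur.

\section{Exponentially growing solutions}
Write
$$\Lambda=\Delta-\partial_t,\qquad P(y)=-\Lambda y+H(\nabla y).$$
We begin by flattening a slightly curved moving front. Fix
\begin{equation}\label{par}
c\in\R,\qquad 0<\ell\leq1,\qquad 0<\eta\leq\tfrac1{16},\qquad
0<\delta\leq\tfrac18\ell\eta^2 .
\end{equation}
Let $z'=(z'_0,z'_2,\dots,z'_n)=(t,x_2,\dots,x_n)$ and
\begin{equation}\label{front}
\gamma(z')=\eta\ell\sum_i\big(1-\cos(z'_i/\ell)\big),\qquad
s=x_1+ct-\gamma(z')+\frac\delta2 .
\end{equation}
We use $(s,z')$ as coordinates, with partial derivatives $\partial_s$
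and $\partial'_i$, and put $\nabla'=(0,\partial'_2,\dots,\partial'_n)$
and $\Delta'=\nabla'\cdot\nabla'$. The symbols $\nabla$, $\Delta$ and
$\partial_t$ keep their meaning in the variables $(t,x)$. Thus
\begin{equation}\label{coord}
\begin{gathered}
\nabla=(e_1-\nabla'\gamma)\partial_s+\nabla',\qquad
\partial_t=(c-\partial'_0\gamma)\partial_s+\partial'_0,\\
\Delta=(1+|\nabla'\gamma|^2)\partial_s^2
-2\nabla'\gamma\cdot\nabla'\partial_s-(\Delta'\gamma)\partial_s+\Delta'.
\end{gathered}
\end{equation}
By a \emph{trigonometric polynomial} we mean a real finite sum
$\sum_k\psi_k(s)e^{ik\cdot z'}$ with $k\in\ell^{-1}\mathbb Z^n$ and
smooth $\psi_k$. The next proposition continues any such function across
the front $\{s=0\}$ as an approximate solution. The depth $\delta$ of
the continuation does not depend on the function.

\begin{proposition}\label{pro1}
There is $\eta\in(0,1/16]$, depending only on $n$, $C_H$ and $r_0$, with
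the following property. Let $c,\ell,\delta$ satisfy \eqref{par}, let
$\psi$ be a trigonometric polynomial, and let $0<\epsilon<1$. For all
large $K$ there is a real function $W\in C^2(\{s\leq\delta\})$,
vanishing for $s\leq0$, such that
\begin{equation}\label{goal}
|W|+|\nabla W|\leq e^{2Ks},\qquad
|P(\psi+W)|\leq\epsilon\,(1+Ke^{-Ks})\qquad\mbox{for } 0\leq s\leq\delta .
\end{equation}
\end{proposition}

In this section $C$ depends only on $n$, $C_H$ and $r_0$, while $C'$ may
depend on everything except $K$. We assume
\begin{equation}\label{Klarge}
K\geq\max\{1/\ell,\ (1+|c|)/\eta\}
\end{equation}
and write $\sigma=Ks$ and $\partial_\sigma=K^{-1}\partial_s$.

We introduce an additional variable $\vartheta\in\R/2\pi\mathbb Z$. Let
$\A$ be the Banach space of functions
$$a(s,z',\vartheta)=\sum_{k\in\ell^{-1}\mathbb Z^n}\ \sum_{j\in\mathbb Z}
a_{k,j}(s)\,e^{ik\cdot z'+ij\vartheta},\qquad a_{k,j}\in C([0,\delta]),$$
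with finite norm
$$\|a\|=\sum_{k,j}\ \sup_{0\leq s\leq\delta}e^{(\ell-s/\eta)|k|}\,|a_{k,j}(s)| .$$
Set $\|a\|_d=\sum_{d_1+d_2\leq d}\|\partial_\sigma^{d_1}\partial_\vartheta^{d_2}a\|$.
Let $\Pi$ be the projection onto the frequencies $|k|\leq\eta^2K$, and let
$$Ia=\int_0^sa\,ds',\qquad A_\mu=(\partial_\sigma+\mu)^2+\partial_\vartheta^2 .$$
An element of $\Pi\A$ with $\|a\|_d<\infty$ is of class $C^d$ in all
variables. By \eqref{front} and \eqref{Klarge},
\begin{equation}\label{gam}
\|\partial'_i\gamma\|+K^{-1}\|\Delta'\gamma\|
+K^{-1}\|c-\partial'_0\gamma\|\leq C\eta .
\end{equation}

\begin{lemma}\label{lem1}
The following hold.
\begin{itemize}
\item[(i)] $\|ab\|\leq\|a\|\,\|b\|$, \ $\sup|a|\leq\|a\|$ \ and \
$\sup|a-\Pi a|\leq e^{-4K\delta}\|a\|$.
\item[(ii)] $\|\partial'_iIa\|\leq\eta\|a\|$, \ $\|s^{-1}Ia\|\leq\|a\|$
\ and \ $\|\partial'_i\Pi a\|\leq\eta^2K\|a\|$.
\item[(iii)] Let $g\in\Pi\A$ be real. Each equation below has a real
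solution $a\in\Pi\A$, linear in $g$, with the stated bound:
$$\begin{array}{lll}
(\partial_\sigma+2)a=g, & \|a\|_1\leq C\|g\|, &
\mbox{if $g$ is independent of $\vartheta$;}\smallskip\\
A_1a=g, & \|a\|_2\leq C\|g\|, & \mbox{if $g_{k,\pm1}=0$ for all $k$;}\smallskip\\
A_{1/8}\,a=g, & \|a\|_2\leq C\|g\|. &
\end{array}$$
In the first case $a$ is independent of $\vartheta$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\ell-s/\eta\geq\ell/2$, the weight is at least $1$ and is
submultiplicative in $k$. For $|k|>\eta^2K$ it is at least
$e^{\ell\eta^2K/2}\geq e^{4K\delta}$. This gives (i). The first bound in
(ii) follows from $|k|\int_0^se^{-(s-s')|k|/\eta}ds'\leq\eta$. The second
holds because the weight decreases in $s$, and the third is immediate.

For real $\mu$ with $|\mu|\geq1/8$, a right inverse of
$\partial_\sigma+\mu$ is
$$J_\mu g(s)=K\int_{s_\mu}^se^{-\mu K(s-s')}g(s')\,ds',\qquad
s_\mu=\begin{cases}0,&\mu>0,\\ \delta,&\mu<0.\end{cases}$$
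If $|k|\leq\eta^2K$, the weights at $s$ and $s'$ differ by a factor of
at most $e^{\eta K|s-s'|}$. Hence, on each Fourier coefficient, $J_\mu$
has norm at most $(|\mu|-\eta)^{-1}\leq2/|\mu|$. The first equation in
(iii) is solved by $J_2g$.

On the $j$-th harmonic,
$A_\mu=(\partial_\sigma+\mu-|j|)(\partial_\sigma+\mu+|j|)$. In both
remaining cases $|\mu\pm j|\geq(1+|j|)/8$ for every harmonic that
occurs. We take $a_{k,j}=J_{\mu+|j|}J_{\mu-|j|}\,g_{k,j}$, which gains a
factor $C(1+|j|)^{-2}$. Then
$$\partial_\sigma a_{k,j}=J_{\mu-|j|}\,g_{k,j}-(\mu+|j|)a_{k,j}$$
gains a factor $C(1+|j|)^{-1}$, and $\partial_\sigma^2a_{k,j}$ is bounded
by means of the equation. Summing over $k$ and $j$ proves (iii).
\end{proof}

We next let $H$ act on $\A$. Put
$\xi_0(\vartheta)=e_1\cos\vartheta-e_2\sin\vartheta$. Fix
$r_1\in(0,r_0/8]$, depending on $r_0$ and $n$, such that
$\xi_0(\vartheta)+\zeta$ is within distance $r_0/2$ of $S^{n-1}$
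whenever $|\operatorname{Im}\vartheta|\leq r_1$ and
$\max_i|\zeta_i|\leq r_1$. Let
$$\sigma_0=\max\{2/r_0,\ |\log\epsilon|/r_1\}.$$

\begin{lemma}\label{lem2}
Let $M$ be $L$ or one of the derivatives $\partial_{\xi_i}L$. Let
$h\in C([0,\delta])$ vanish for $\sigma\leq\sigma_0$. Then
$$(\zeta_0,\zeta)\longmapsto
h(s)\,M\big(\sigma(1+\zeta_0)+\log\epsilon,\ \xi_0(\vartheta)+\zeta\big)$$
maps the set $\{\|\zeta_i\|\leq r_1/2,\ 0\leq i\leq n\}\subset\A^{1+n}$
into $\A$. Its bound and its Lipschitz constant are at most
$C\sup_s\sigma|h(s)|$.
\end{lemma}

\begin{proof}
First let the $\zeta_i$ be complex numbers with $|\zeta_i|\leq r_1$, and
let $|\operatorname{Im}\vartheta|\leq r_1$. For $\sigma\geq\sigma_0$, the
first argument $w$ of $M$ satisfies $|w-\sigma|\leq2r_1\sigma$, so it
lies in the sector of (H2). The expression is therefore holomorphic in
$(\zeta_0,\zeta,\vartheta)$ and bounded by $Ch^*$, where
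$h^*=\sup_s\sigma|h(s)|$. Expand it as
$$\sum_{j,\nu}c_{j,\nu}(s)\,e^{ij\vartheta}\,\zeta_0^{\nu_0}\cdots\zeta_n^{\nu_n}.$$
Cauchy's estimates give
$\sup_s|c_{j,\nu}|\leq Ch^*e^{-r_1|j|}r_1^{-|\nu|}$. By Lemma
\ref{lem1}(i), the series and its differentiated series converge in
$\A$ when $\|\zeta_i\|\leq r_1/2$, with sums bounded by $Ch^*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro1}]
Given phases $\phi(s,z')$, $\theta(s,z')$ and a profile
$V(s,z',\vartheta)$, the function $F=e^{K\phi}V(s,z',K\theta)$ satisfies
\begin{equation}\label{chain}
\nabla F=Ke^{K\phi}\,\mathcal D_\phi V,\qquad
\Lambda F=K^2e^{K\phi}\,\mathcal P_\phi V .
\end{equation}
The right sides are evaluated at $\vartheta=K\theta$, and
\begin{align}
\mathcal D_\phi V={}&V\nabla\phi+V_\vartheta\nabla\theta+K^{-1}\nabla V,\nonumber\\
\mathcal P_\phi V={}&|\nabla\phi|^2V+2(\nabla\phi\cdot\nabla\theta)V_\vartheta
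+|\nabla\theta|^2V_{\vartheta\vartheta}
+K^{-1}\big(V\Lambda\phi+V_\vartheta\Lambda\theta\big)\label{prof}\\
&+2K^{-1}\big(\nabla\phi\cdot\nabla V+\nabla\theta\cdot\nabla V_\vartheta\big)
+K^{-2}\Lambda V .\nonumber
\end{align}
Here $\nabla$ and $\Lambda$ act on profiles at fixed $\vartheta$. Fix a
continuous function $0\leq\varrho\leq1$ with $\varrho(\sigma)=0$ for
$\sigma\leq\sigma_0$ and $\varrho(\sigma)=1$ for $\sigma\geq\sigma_0+1$.

\medskip
\emph{Step 1. The wave.} Let $\mathcal X$ be the Banach space of triples
$U=(\alpha,\beta,u)$ of real elements of $\Pi\A$ such that $\alpha$ and
$\beta$ are independent of $\vartheta$ and
$$\|U\|_{\mathcal X}=\|\alpha\|_1+\|\beta\|_1+\|u\|_2<\infty .$$
For $U$ in the ball $\mathcal B=\{\|U\|_{\mathcal X}\leq\sqrt\eta\}$, set
$$\phi=s+I\alpha,\qquad\theta=x_2+I\beta,\qquad V=\cos\vartheta+u,\qquad
Y=\epsilon K^{-1}e^{K\phi}V(s,z',K\theta).$$
Let $O(\eta)$ stand for an affine function of $U$, with values in $\A$
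or $\A^n$, whose constant term and linear part have norm at most
$C\eta$. From \eqref{coord}, \eqref{gam} and Lemma \ref{lem1}(ii),
\begin{equation}\label{list}
\begin{array}{ll}
\nabla\phi=(1+\alpha)e_1+O(\eta), & \nabla\theta=e_2+\beta e_1+O(\eta),\smallskip\\
K^{-1}\Lambda\phi=\partial_\sigma\alpha+O(\eta), &
K^{-1}\Lambda\theta=\partial_\sigma\beta+O(\eta),\smallskip\\
K^{-1}\nabla u=e_1\partial_\sigma u+O(\eta),\qquad &
K^{-1}\nabla u_\vartheta=e_1\partial_\sigma u_\vartheta+O(\eta),\smallskip\\
K^{-2}\Lambda u=\partial_\sigma^2u+O(\eta). &
\end{array}
\end{equation}
Insert these in \eqref{prof}. If the terms $O(\eta)$ are omitted, the
result is a cubic polynomial in $U$ with no constant term and with
linear part
$$\mathcal LU=A_1u+\cos\vartheta\,(\partial_\sigma+2)\alpha
-\sin\vartheta\,(\partial_\sigma+2)\beta .$$
Consequently $\mathcal P_\phi V-\mathcal LU$ has norm at most $C\eta$ and
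Lipschitz constant at most $C\sqrt\eta$ on $\mathcal B$.

We also have $K\phi=\sigma(1+\zeta_0)$ and
$\mathcal D_\phi V=\xi_0+\zeta$, where $\zeta_0=s^{-1}I\alpha$. On
$\mathcal B$ all the $\zeta_i$ have norm at most $C\sqrt\eta$ and
Lipschitz constant at most $C$. For small $\eta$, Lemma \ref{lem2}
allows us to define
$$\mathcal F(U)=\mathcal P_\phi V
-K^{-1}\varrho(\sigma)L(K\phi+\log\epsilon,\mathcal D_\phi V)\in\A .$$
The last term has norm and Lipschitz constant at most
$C\delta\leq C\eta$, because $\sigma/K\leq\delta$. This is the point at
which the bound $|L|\leq C_H|w|$, that is $q\leq1$, is essential.

Split a real element of $\Pi\A$ into its $\cos\vartheta$ part, its
$\sin\vartheta$ part and the rest. Lemma \ref{lem1}(iii) then gives a
right inverse $\mathcal L^{-1}$ with values in $\mathcal X$ and norm at
most $C$. The map
$$U\longmapsto-\mathcal L^{-1}\Pi\big(\mathcal F(U)-\mathcal LU\big)$$
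has norm at most $C\eta$ and Lipschitz constant at most $C\sqrt\eta$ on
$\mathcal B$. For small $\eta$ it is a contraction of $\mathcal B$ into
itself. Its fixed point satisfies $\Pi\mathcal F(U)=0$ and
$\|\mathcal F(U)\|\leq C$, so $|\mathcal F(U)|\leq Ce^{-4K\delta}$ by
Lemma \ref{lem1}(i).

For small $\eta$ we also have $|\zeta_0|\leq1/4$, $|V|\leq2$ and
$1/2\leq|\mathcal D_\phi V|\leq2$. By \eqref{chain} and the definition
of $L$, it follows that on $\{0\leq s\leq\delta\}$
\begin{gather}
|\nabla Y|\geq\tfrac12\epsilon\,e^{3\sigma/4},\qquad
K|Y|+|\nabla Y|\leq4\epsilon\,e^{5\sigma/4},\label{Ysize}\\
|-\Lambda Y+\varrho H(\nabla Y)|=\epsilon Ke^{K\phi}|\mathcal F(U)|
\leq CKe^{-2K\delta}.\label{Yeq}
\end{gather}

\medskip
\emph{Step 2. The signal.} Keep $\phi$, $\theta$ and $V$ from Step 1, and
let
$$B=\varrho(\sigma)\,\nabla_\xi L(K\phi+\log\epsilon,\mathcal D_\phi V).$$
At $\vartheta=K\theta$ this equals $\varrho\,\nabla H(\nabla Y)$. Lemma
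\ref{lem2} gives
$$\|K^{-1}B\|\leq C\delta,\qquad\|e^{-\sigma/8}B\|\leq C .$$
We seek $Z=K^{-2}e^{\sigma/8}\tilde u(s,z',K\theta)$ with real
$\tilde u\in\Pi\A$. By \eqref{chain}, with $s/8$ in place of $\phi$,
$$(-\Lambda+B\cdot\nabla)(\psi+Z)=e^{\sigma/8}(S-\mathcal T\tilde u),$$
where
$$S=e^{-\sigma/8}(-\Lambda\psi+B\cdot\nabla\psi),\qquad
\mathcal T\tilde u=\mathcal P_{s/8}\,\tilde u-K^{-1}B\cdot\mathcal D_{s/8}\,\tilde u .$$
Since $\psi$ is a trigonometric polynomial, $\|S\|\leq C'$. The functions
$\nabla s-e_1$, $\nabla\theta-e_2$, $K^{-1}\Lambda s$ and
$K^{-1}\Lambda\theta$ have norm at most $C\sqrt\eta$. Together with the
last three relations in \eqref{list}, applied to $\tilde u$, this yields
$$\|(\mathcal T-A_{1/8})\tilde u\|\leq C\sqrt\eta\,\|\tilde u\|_2
\qquad\mbox{for }\tilde u\in\Pi\A .$$
We make the final choice of $\eta$ so that Lemma \ref{lem1}(iii) and a
Neumann series solve $\Pi\mathcal T\tilde u=\Pi S$ with
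$\|\tilde u\|_2\leq C'$. Using Lemma \ref{lem1}(i) again, we obtain
\begin{gather}
K|Z|+|\nabla Z|\leq C'K^{-1}e^{\sigma/8},\label{Zsize}\\
\big|\big(-\Lambda+\varrho\,\nabla H(\nabla Y)\cdot\nabla\big)(\psi+Z)\big|
\leq C'e^{-2K\delta}.\label{Zeq}
\end{gather}

\medskip
\emph{Step 3. The error.} Put $p=\nabla Y$ and $r=\nabla(\psi+Z)$, so that
$|r|\leq C'e^{\sigma/8}$. By \eqref{Yeq} and \eqref{Zeq},
\begin{equation}\label{err}
|P(\psi+Y+Z)|\leq\big|H(p+r)-\varrho H(p)-\varrho\nabla H(p)\cdot r\big|
+C'Ke^{-2K\delta}.
\end{equation}
Cauchy's estimates in (H2) show that
$|\nabla^2H(p)|\leq C|p|^{-1}\log|p|$ for $|p|>e^{1/r_0}$. By
\eqref{Ysize} and Taylor's formula, there is $\sigma_1\geq\sigma_0+1$,
independent of $K$, such that for $\sigma\geq\sigma_1$ the first term on
the right of \eqref{err} is at most
$$C'\sigma\,e^{-3\sigma/4}\,e^{\sigma/4}\leq\epsilon/2 .$$
For $0\leq\sigma\leq\sigma_1$ that term is at most $C'$, which is less
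than $\epsilon Ke^{-\sigma}$ when $K$ is large. Hence, for large $K$,
$$|P(\psi+Y+Z)|\leq\epsilon\,(1+Ke^{-\sigma})\qquad\mbox{on }\{0\leq s\leq\delta\}.$$

Finally let $W=\kappa(\sigma)(Y+Z)$, where $\kappa$ is a fixed smooth
function vanishing for $\sigma\leq1/2$ and equal to $1$ for
$\sigma\geq1$. On $\{0\leq\sigma\leq1\}$ we have $\varrho=0$, so
$|\Lambda(Y+Z)|\leq C'$. There \eqref{gam}, \eqref{Ysize} and
\eqref{Zsize} give
$$|P(\psi+W)|\leq C'+CK|\nabla(Y+Z)|+CK^2|Y+Z|\leq C'+C\epsilon K .$$
On the whole strip,
$|W|+|\nabla W|\leq(C\epsilon+C'/K)e^{2\sigma}$. We obtain \eqref{goal}
by carrying out the construction with $\epsilon$ divided by a large
constant $C$, and then taking $K$ large.
\end{proof}

\section{Enlargement of the control region}
By (H1), $H$ has subquadratic growth, so the classical theory applies
\cite[Chapters IV and V]{LSU}. For $y_0\in C_0(\Omega)$ and
$f\in L^\infty(Q)$, the equation $P(y)=f$ has a unique solution
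$y_f\in C(\overline Q)$ with the initial and boundary values in
\eqref{sys} which belongs to $W^{2,1}_m((\tau,T)\times\Omega)$ for all
$\tau>0$ and $m<\infty$. For fixed $\tau$ and $m$, its norm in that space
is bounded in terms of $\|y_0\|_\infty$ and $\|f\|_\infty$. We fix
$m>n+2$, so that $\nabla y_f$ is bounded and H\"older continuous for
$t\geq\tau$. If $f$ is smooth, then $y_f\in C^{1,2}(Q)$.

For two functions in this class, $H(\nabla y)-H(\nabla\tilde y)$ is a
bounded drift applied to $y-\tilde y$ when $t\geq\tau$. So the comparison
principle holds: if $P(y)\leq P(\tilde y)$ almost everywhere and
$y\leq\tilde y$ on the parabolic boundary, then $y\leq\tilde y$. In
particular
\begin{equation}\label{stab}
\|y_f-y_g\|_{L^\infty(Q)}\leq T\|f-g\|_{L^\infty(Q)},
\end{equation}
however large the solutions are.

Fix $y_0$. For an open set $G\subset Q$, let $\mathcal R(G)$ be the
closure in $C_0(\Omega)$ of
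$$\{y_f(T):\ f\in C_c(G)\}.$$

\begin{lemma}\label{lem3}
Let $\mathbb B\subset Q$ be an open ball of $\R^{1+n}$. Let
$z_*\in\partial\mathbb B\cap Q$ be a point where the normal to
$\partial\mathbb B$ is not parallel to the time axis. Then $z_*$ has an
open neighborhood $D\subset Q$ such that
$$\mathcal R(G\cup D)=\mathcal R(G)\qquad
\mbox{for every open $G$ with }\mathbb B\subset G\subset Q .$$
\end{lemma}

\begin{proof}
Translate $z_*$ to the origin and rotate the space variables. There are
then $c\in\R$ and $C_0>0$ such that all points near the origin and
outside $\mathbb B$ satisfy
\begin{equation}\label{out}
x_1+ct\leq C_0|z'|^2 .
\end{equation}
Take $\eta$ from Proposition \ref{pro1}. Since
$\gamma\geq\eta|z'|^2/(5\ell)$ for $|z'|\leq\ell$, we can choose $\ell$ so
that $\gamma\geq(C_0+1)|z'|^2$ there. Let
$$N=\{|s|<\delta,\ |z'|<2\sqrt\delta\},\qquad
D=\{0<s<3\delta/4,\ |z'|<\sqrt\delta\}.$$
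We choose $\delta$ as in \eqref{par} and so small that
$2\sqrt\delta<\ell$, $\overline N\subset Q$, and \eqref{out} holds on
$N\setminus\mathbb B$. The origin belongs to $D$. On
$N\setminus\mathbb B$ we have $s\leq\delta/2-|z'|^2$, so
\begin{equation}\label{lens}
(N\cap\{s\geq0\})\setminus\mathbb B\subset\overline D .
\end{equation}
Fix $\chi\in C_c^\infty(N)$ with $0\leq\chi\leq1$ and $\chi=1$ near
$\overline D$.

By \eqref{stab}, it suffices to prove that the final state of $y_f$ lies
in $\mathcal R(G)$ for each $f\in C_c^\infty(G\cup D)$. Let
$0<\epsilon<1$. Below, $C$ is independent of $\epsilon$ and $K$. Near
$\overline N$, the function $y_f$ can be approximated in $C^{1,2}$ by
trigonometric polynomials: mollify it, cut it off and extend it
periodically in $z'$, and truncate its Fourier series. Patching with a
fixed cut-off gives a function $\tilde y$ which equals $y_f$ outside a
compact subset of $Q$, equals a trigonometric polynomial $\psi$ on $N$,
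and satisfies
$$|P(\tilde y)-f|\leq\epsilon,\qquad|\nabla\tilde y-\nabla y_f|\leq1 .$$
Take $K$ and $W$ from Proposition \ref{pro1} and set
$y^a=\tilde y+\chi W$.

By \eqref{lens}, the compact set
$$\Gamma=(\supp f\setminus D)\ \cup\
\big(\supp\chi\cap\supp(1-\chi)\cap\{s\geq0\}\big)$$
is contained in $G$. Choose $\chi_1\in C_c(G)$ with $0\leq\chi_1\leq1$ and
$\chi_1=1$ on $\Gamma$. The new force is
$$g=\chi_1P(y^a)\in C_c(G).$$
Consider a point outside $\Gamma$. If it lies in
$\supp\chi\cap\{s\geq0\}$, then $\chi=1$ and $y^a=\psi+W$ near it.
Otherwise $y^a=\tilde y$ near it. In that case the point is not in $D$,
so $f$ vanishes there. Therefore
\begin{equation}\label{res}
|P(y^a)-g|\leq\epsilon+\epsilon\chi Ke^{-Ks}\,\mathbf 1_{\{s\geq0\}}
\qquad\mbox{in }Q .
\end{equation}

We absorb the last term with a barrier. Let $b=\chi\,b_0(s)$, where
$$b_0(s)=\begin{cases}\epsilon(s-K^{-1}),&s\leq0,\\
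-\epsilon K^{-1}e^{-Ks},&s\geq0.\end{cases}$$
This function is $C^{1,1}$ and is supported in $N$. With
$s_+=\max\{s,0\}$, and since $|\nabla s|\geq1$,
$$|\nabla b|\leq C\epsilon e^{-Ks_+},\qquad
-\Lambda b\geq\epsilon\chi Ke^{-Ks}\,\mathbf 1_{\{s\geq0\}}-C\epsilon
\quad\mbox{a.e.}$$
On $N$ we have $|\nabla y^a|\leq Ce^{2Ks_+}$ by \eqref{goal}. Hence (H1)
gives
$$|H(\nabla y^a\pm\nabla b)-H(\nabla y^a)|
\leq C(1+Ks_+)\,\epsilon e^{-Ks_+}\leq C\epsilon .$$
Combining these bounds with \eqref{res}, we get
$$P(y^a-b)\leq g+C\epsilon,\qquad P(y^a+b)\geq g-C\epsilon
\qquad\mbox{a.e. in }Q .$$
The functions $y^a\pm b$ agree with $y_f$ near $\partial Q$. The
comparison principle yields
$$y^a-b-CT\epsilon\leq y_g\leq y^a+b+CT\epsilon .$$
So the final states of $y_g$ and $y_f$ differ by at most $CT\epsilon$,
and $\epsilon$ is arbitrary.
\end{proof}

We pass from this local statement to a global one by sweeping with
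ellipsoids, as in Nirenberg's proof of the strong maximum principle
\cite{N}.

\begin{proposition}\label{pro2}
Let $Q_\omega=(0,T)\times\omega$. Then $\mathcal R(Q_\omega)=\mathcal R(Q)$.
\end{proposition}

\begin{proof}
Call an open set $D\subset Q$ \emph{removable} if
$\mathcal R(G\cup D)=\mathcal R(G)$ for every open $G$ with
$Q_\omega\subset G\subset Q$. Open subsets and finite unions of removable
sets are removable. Since the forces have compact support, so are
arbitrary unions. Thus there is a largest removable set $\mathcal G$, and
it contains $Q_\omega$. We must show that $\mathcal G=Q$.

Suppose that, for some $t_1$, the slice $\{x:(t_1,x)\in\mathcal G\}$ is not
all of $\Omega$. It is open and nonempty, so it has a boundary point
$x^*\in\Omega$. Pick $\bar x$ in the slice with
$|\bar x-x^*|<\operatorname{dist}(\bar x,\partial\Omega)$, and let
$$E_a=\Big\{(t,x):\ \frac{(t-t_1)^2}{\tau^2}+\frac{|x-\bar x|^2}{a^2}<1\Big\},$$
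where $\tau>0$ is so small that $\overline{E_\tau}\subset\mathcal G$. There
is a largest $a$ with $E_a\subset\mathcal G$, and
$\tau<a\leq|\bar x-x^*|$. Hence $\overline{E_a}\subset Q$, and
$\partial E_a$ contains a point $z_*\notin\mathcal G$. This point is
neither of the poles $(t_1\pm\tau,\bar x)$, which lie in
$\overline{E_\tau}$. So the normal at $z_*$ is not parallel to the time
axis.

Let $\mathbb B\subset E_a$ be a ball tangent to $\partial E_a$ at $z_*$,
and take $D$ from Lemma \ref{lem3}. The ball $\mathbb B$ is removable.
Thus, for every open $G$ with $Q_\omega\subset G\subset Q$,
$$\mathcal R(G\cup D)\subset\mathcal R(G\cup\mathbb B\cup D)
=\mathcal R(G\cup\mathbb B)=\mathcal R(G).$$
So $D$ is removable, which contradicts $z_*\notin\mathcal G$.
\end{proof}

\section{Controllability and the sharp exponent}
By Proposition \ref{pro2}, approximate controllability may be checked
with forces acting in all of $Q$. To reach a trajectory exactly, we also
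need the following linear result from \cite{DFGZ}.

\begin{lemma}\label{lem4}
For all $T,R>0$ there is $C_*=C_*(\Omega,\omega,T,R)$ with the following
property. If $\|B\|_{L^\infty(Q)}\leq R$ and $u_0\in L^2(\Omega)$, there is
$v$ with $\|v\|_{L^\infty}\leq C_*\|u_0\|_{L^2}$ such that the solution of
$$u_t-\Delta u+B\cdot\nabla u=v\,\mathbf 1_\omega,\qquad
u|_{\partial\Omega}=0,\qquad u(0)=u_0$$
satisfies $u(T)=0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th1}]
It suffices to show that every $y_1\in C_c^\infty(\Omega)$ belongs to
$\mathcal R(Q)$. Let $\bar y$ be the solution with initial state $y_0$ and
no force. Let $\kappa(t)$ be smooth, with $\kappa=0$ on $[0,T/2]$ and
$\kappa(T)=1$. Put $y=(1-\kappa)\bar y+\kappa y_1$. Then
$$f=P(y)=\kappa'(y_1-\bar y)-\kappa\Delta y_1-(1-\kappa)H(\nabla\bar y)+H(\nabla y)$$
is bounded and continuous, and vanishes for $t\leq T/2$.

Multiplying $f$ by cut-offs, we obtain uniformly bounded
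$f_i\in C_c(Q)$ which vanish for $t\leq T/2$ and converge to $f$ in
$L^m(Q)$. The difference $y_{f_i}-y$ vanishes for $t\leq T/2$. For
$t\geq T/2$ it solves a linear heat equation with a uniformly bounded
drift and with source $f_i-f$. It therefore tends to zero uniformly, and
$y_{f_i}(T)\to y_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $\hat v$ be the control of $\hat y$, and let $0<\epsilon<1$. The
constants below do not depend on $\epsilon$. By Theorem \ref{th1}, we can
arrange that $\|y(T/4)-\hat y(T/4)\|_\infty\leq\epsilon$. On $(T/4,T/2)$
we use the control $\hat v$. Then $|y-\hat y|\leq\epsilon$ there, by
comparison. On $(T/3,T/2)$ the difference solves a homogeneous linear
equation with a uniformly bounded drift. So $u_0=y(T/2)-\hat y(T/2)$ has
norm at most $C\epsilon$ in the trace space $W_m^{2-2/m}(\Omega)$.

Let $\mathcal Y$ be the closed unit ball of
$C([T/2,T];C^1(\overline\Omega))$. For $\bar u\in\mathcal Y$, the drift
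$$B[\bar u]=\int_0^1\nabla H(\nabla\hat y+\tau\nabla\bar u)\,d\tau$$
is bounded by a fixed $R$. It depends continuously on $\bar u$ in the
uniform norm. Let $\mathcal S(\bar u)$ be the set of solutions on
$(T/2,T)$ of
$$u_t-\Delta u+B[\bar u]\cdot\nabla u=v\,\mathbf 1_\omega,\quad
u|_{\partial\Omega}=0,\quad u(T/2)=u_0,\quad u(T)=0,$$
with $\|v\|_\infty\leq C_*\|u_0\|_{L^2}$. This set is convex, and it is
nonempty by Lemma \ref{lem4}. Its elements have norm at most $C\epsilon$
in $W^{2,1}_m$. For small $\epsilon$, all the sets $\mathcal S(\bar u)$ thus
lie in one compact subset of $\mathcal Y$. The graph of $\mathcal S$ is
closed, by weak-$*$ compactness of the controls. Kakutani's theorem gives
$u\in\mathcal S(u)$. Then $y=\hat y+u$ solves the equation on $(T/2,T)$
with control $\hat v+v$, and $y(T)=\hat y(T)$.
\end{proof}

The negative half of Theorem \ref{th2} is the waiting time phenomenon of
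\cite{PZ}. We include a short proof, using a barrier that blows up at the
boundary of a ball, in the spirit of \cite{LL}.

\begin{proof}[Proof of Theorem \ref{th2}]
For $q\leq1$, apply Theorem \ref{th1} and Corollary \ref{cor1}. Let
$q>1$. Changing $y$ to $-y$ if necessary, we may assume $\lambda>0$. We may
also assume that the closed ball $\{|x|\leq R\}$ lies in
$\Omega\setminus\overline\omega$. Fix $a>1/(q-1)$ and set
$$d=R^2-|x|^2,\qquad\Phi=\exp(d^{-a}).$$
For small $d>0$ we have $|\nabla\Phi|\geq aR\,d^{-a-1}\Phi\geq\Phi$.
Therefore
$$\Delta\Phi\leq Cd^{-2a-2}\Phi,\qquad
H(\nabla\Phi)\geq\lambda aR\,d^{-a-1-aq}\,\Phi .$$
Since $a+1+aq>2a+2$, there is $C_1>0$ such that
$-\Delta\Phi+H(\nabla\Phi)\geq-C_1$ in $\{|x|<R\}$.

Choose $y_0\in C_0(\Omega)$ with $y_0\leq-M$ on this ball. For any control,
$y$ is bounded and satisfies $P(y)=0$ over the ball, while $\Phi\to\infty$
at its boundary. Comparison in slightly smaller balls gives
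$y\leq\Phi+C_1t-M$. With $M=\Phi(0)+C_1T+1$ we obtain $y(T,0)\leq-1$ for
every control. So neither null nor approximate controllability holds in
time $T$.
\end{proof}

\noindent{\bf Remark.} The wave in Section 2 oscillates in a second space
variable, and its construction uses the holomorphy in (H2). Our argument
therefore does not cover $n=1$, or Hamiltonians that satisfy only (H1).

\end{document}
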